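\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\WD}{WD}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\Kbar}{\overline{K}}
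\newcommand{\kbar}{\overline{k}}

\begin{document}
\title{Independence of $\ell$ of cohomological good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth proper variety of any dimension over a finite extension of $\Q_p$. Suppose that, for one prime $\ell$, Frobenius acts on the $\ell$-adic cohomology of $Y$ with the weights that good reduction would give. We prove that the same then holds for every prime, including $p$, and that the Weil--Deligne representations on each cohomology group are compatible. We deduce an $\ell$-adic criterion for a singular model to have crystalline cohomology. We also construct a canonical good reduction locus for every smooth proper family, and we prove the global monodromy conjecture of Liu and Zhu for the cohomology of the family over this locus.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ whose residue field $k$ has $q$ elements.

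For an abelian variety over $K$, any one prime detects good reduction. Good reduction is equivalent to the $\ell$-adic Tate module being unramified for some $\ell\neq p$ \cite{ST}, and to the $p$-adic Tate module being crystalline \cite{CI, Breuil}. The cohomology of a general smooth proper variety $Y$ does not decide whether $Y$ has good reduction, but different primes should still give the same information. More precisely, Fontaine \cite[2.4]{Fontaine} conjectured that the Weil--Deligne representation $H^m_\ell(Y)$ attached to $H^m(Y_{\Kbar},\Q_\ell)$ is independent of $\ell$, with $\ell=p$ allowed.

On the level of traces, this is known if $Y$ has a smooth proper model \cite{WeilII, KM, Tsuji} or if $\dim Y\leq 2$ \cite{Ochiai, Saito}. For arbitrary $Y$, Ochiai \cite{Ochiai} proved it for the alternating sum over $m$. The difficulty is to separate the degrees. When the reduction is bad, one Frobenius eigenvalue can occur in several degrees, and the ranks of the differentials in the weight spectral sequence are not known to be independent of $\ell$.

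We separate the degrees as soon as one prime sees the weights of good reduction. Call $Y$ \emph{$\ell$-pure} if, for every $m$, the eigenvalues of a geometric Frobenius lift on $H^m_\ell(Y)$ are algebraic numbers whose complex absolute values are all $q^{m/2}$. This condition does not involve a model of $Y$.

\begin{thm}[cf.~Theorem~\ref{thm:main}]\label{intro:main}
Let $Y$ be a smooth proper variety over $K$ which is $\ell$-pure for one prime $\ell$, possibly $\ell=p$.
\begin{enumerate}
\item $Y$ is $\ell$-pure for every prime $\ell$.
\item For every $m$ and every element $g$ of the Weil group of nonnegative degree, $\tr(g;H^m_\ell(Y))$ is an integer independent of $\ell$.
\item Let $L$ be a finite extension of $K$ and let $\ell\neq p$. Then $H^m(Y_{\Kbar},\Q_\ell)$ is unramified over $L$ if and only if $H^m(Y_{\Kbar},\Q_p)$ is crystalline over $L$. Both hold for some $L$.
\end{enumerate}
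\end{thm}

In this case we simply say that $Y$ is \emph{pure}. For projective threefolds, purity of the middle cohomology is enough to separate the degrees (Theorem~\ref{thm:threefolds}).

\bigskip

Our first application produces crystalline representations from singular models.

\begin{thm}[Theorem~\ref{thm:singular}]\label{intro:singular}
Let $\calY$ be a proper $\calO_K$-scheme with smooth generic fiber $Y$. Suppose that, for one prime $\ell\neq p$, the specialization map
\[
H^m(\calY_{\kbar},\Q_\ell)\to H^m(Y_{\Kbar},\Q_\ell)
\]
is surjective for all $m$. Then $H^m(Y_{\Kbar},\Q_p)$ is crystalline for all $m$.
\end{thm}

The hypothesis holds, for example, if the $\Q_\ell$-vanishing cycles of $\calY$ are zero. Nothing else is required of the singularities.

The second application concerns families. Shimizu \cite[\S 10]{Shimizu} considered a smooth proper family of relative dimension at most two. He showed that the points with potentially good cohomology are the classical points of an open set which works for all primes at once. We obtain such a set in every relative dimension. Call an open subset of an adic space \emph{retrocompact} if it meets every quasi-compact open subset in a quasi-compact set.

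\begin{thm}[Theorems~\ref{thm:locus} and \ref{thm:cover}]\label{intro:locus}
Let $f\colon Y\to X$ be a smooth proper morphism of varieties over $K$. There is a unique retrocompact open subset $U\subset X^{\ad}$ such that, for every classical point $x$ and every prime $\ell$,
\[
x\in U\iff Y_x\text{ is $\ell$-pure}.
\]
Moreover:
\begin{enumerate}
\item $U$ is quasi-compact if the cohomology of $f$ has infinite local monodromy everywhere at infinity.
\item There is a finite \'etale cover $X'\to X$ such that every $R^mf_\ast\Q_p$ is crystalline at all classical points of $X'$ above $U$. One may take the cover given by full level $\ell$ structure, for any odd prime $\ell\neq p$.
\end{enumerate}
\end{thm}

\begin{rem}
The uniqueness and Part (i) are modeled on the potentially good reduction loci of Shimura varieties, due to Imai and Mieda \cite{IM}. For a fixed $\ell\neq p$, openness around classical points goes back to Kisin \cite{Kisin}.

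Part (ii) is a case of the conjecture of Liu and Zhu \cite[Remark 1.4]{LZ} that a de Rham local system becomes pointwise semistable on a finite \'etale cover. Local forms of this conjecture are known for all de Rham local systems: around classical points by Shimizu \cite{Shimizu}, on curves by Diao, Moon, and Yao \cite{DMY}, and around all adic points by Du \cite{Du}. The global covers obtained in \cite{DMY, Du} are allowed to ramify.
\end{rem}

\begin{rem}
Our results fall short of the conjectures that motivate them. We do not prove Fontaine's conjecture in general, nor the conjecture of Liu and Zhu outside $U$. There are also two differences from Shimizu's theorem. First, we treat all degrees together, except for threefolds. Second, our condition is purity rather than the vanishing of the monodromy operator. Purity implies this vanishing. The converse is a case of the monodromy-weight conjecture, which we neither use nor prove. In relative dimension at most two that conjecture is known, and $U$ has the same classical points as the intersection of Shimizu's loci over all degrees.
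\end{rem}

\medskip

The proof of Theorem~\ref{intro:main} is short. It combines Ochiai's theorem with two facts that come from the complex manifold attached to $Y$: the Betti numbers are independent of $\ell$, and the weights on $H^m_\ell(Y)$ have mean $m$. If $Y$ is pure for one prime, then Ochiai's alternating sum has as many terms as the total Betti number. So nothing can cancel at any other prime, and we learn the multiset of all weights there. It remains to see that each weight lies in the right degree. The multiset and the means determine the sum over $m$ of the squared deviations of the weights on $H^m_\ell(Y)$ from $m$, and this sum turns out to be zero.

\medskip

Section~\ref{sec:WD} collects the facts on Weil--Deligne representations that we use. Section~\ref{sec:main} proves Theorem~\ref{intro:main} and its refinement for threefolds. Section~\ref{sec:models} treats singular and semistable models, and Section~\ref{sec:loci} treats families.

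\medskip
\noindent\textbf{Notation.}
A variety is a separated scheme of finite type over a field. We write $W_K$ for the Weil group, $I_K$ for the inertia group, and $\Phi\in W_K$ for a fixed lift of geometric Frobenius. The elements of $\Phi^aI_K$ have \emph{degree} $a$, and $W_K^+$ is the set of elements of nonnegative degree. The adic space attached to a variety $X$ over $K$ is $X^{\ad}$. Its classical points are the closed points of $X$.

\section{Weil--Deligne representations of smooth proper varieties}\label{sec:WD}

\subsection{Realizations and weights}

Put $E_\ell=\Q_\ell$ for $\ell\neq p$ and $E_p=W(\kbar)[p^{-1}]$. Let $V$ be a $\Q_\ell$-representation of $\Gal(\Kbar/K)$, assumed de Rham if $\ell=p$. By the monodromy theorems of Grothendieck and Berger \cite{Berger}, it gives a Weil--Deligne representation $\WD(V)=(r,N)$ over $E_\ell$ of the same dimension; see \cite{Fontaine} or \cite[\S 10.2]{Shimizu}. Here $r$ is a representation of $W_K$ with $r(I_K)$ finite, and
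\begin{equation}\label{eq:N}
r(\Phi)N=q^{-1}Nr(\Phi).
\end{equation}
We use the following standard properties.
\begin{itemize}
\item $\WD$ is an exact tensor functor, and $\Phi$ acts on $\WD(\Q_\ell(-1))$ by $q$.
\item $\WD$ commutes with restriction to a finite extension $L$ of $K$, up to rescaling $N$.
\item $V$ is unramified over $L$ (if $\ell\neq p$), respectively crystalline over $L$ (if $\ell=p$), if and only if $N=0$ and $r(I_L)=1$.
\end{itemize}

Let $Y$ be a smooth proper variety over $K$. Its $p$-adic cohomology is de Rham \cite{Tsuji, deJong}, so we may put $H^m_\ell(Y):=\WD(H^m(Y_{\Kbar},\Q_\ell))$ for every $\ell$. Choose an embedding of fields $\Kbar\to\C$. By Artin's comparison theorem, the dimension of $H^m_\ell(Y)$ is the Betti number $b_m$ of $Y(\C)$, whatever $\ell$ is.

\begin{defn}
A \emph{realization} is a pair $\lambda=(\ell,\iota)$ of a prime $\ell$ and an embedding of fields $\iota\colon E_\ell\to\C$. We put $H^m_\lambda(Y):=H^m_\ell(Y)\otimes_{E_\ell,\iota}\C$. The \emph{weights} of a complex Weil--Deligne representation are the real numbers $2\log\lvert\alpha\rvert/\log q$, where $\alpha$ runs over the eigenvalues of $r(\Phi)$, with multiplicity.
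\end{defn}

\begin{lem}\label{lem:powers}
Let $r$ be a finite-dimensional complex representation of $W_K$ with $r(I_K)$ finite. If $g\in W_K$ has degree $a$, then $r(g)^e=r(\Phi)^{ae}$ for some $e\geq1$. If $r$ is irreducible, all its weights are equal.
\end{lem}

\begin{proof}
Some power $r(\Phi)^c$ with $c\geq 1$ centralizes the finite group $r(I_K)$, so it is central in $r(W_K)$. Write $g^c=\Phi^{ac}\sigma$ with $\sigma\in I_K$, and take $e=c\cdot\#r(I_K)$. If $r$ is irreducible, then $r(\Phi)^c$ is a scalar by Schur's lemma.
\end{proof}

Thus the weights do not depend on $\Phi$ and do not change under finite extensions of $K$. Let $R$ be the Grothendieck group of the representations in the lemma. It is graded by weight, and we write $\xi_w$ for the component of weight $w$ of $\xi\in R$.

\subsection{The alternating sum}

\begin{thm}[{Ochiai \cite[Theorem B, Theorem 3.1]{Ochiai}}]\label{thm:Ochiai}
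Let $Y$ be a smooth proper variety over $K$ and let $g\in W_K^+$. Then $\sum_m(-1)^m\tr(g;H^m_\ell(Y))$ is a rational integer, and it is the same for all primes $\ell$, including $p$.
\end{thm}

\begin{cor}\label{cor:chi}
The class $\chi(Y):=\sum_m(-1)^m[H^m_\lambda(Y)]\in R$ is independent of $\lambda$.
\end{cor}

\begin{proof}
Take two realizations, and let $r$ be the direct sum of all their cohomology groups. The difference of the two virtual characters at $g$ is a linear function of $r(g)$, and it vanishes for $g\in W_K^+$. Since $r(\Phi)^{-1}$ is a polynomial in $r(\Phi)$, the linear span of $r(W_K^+)$ contains $r(W_K)$. So the virtual characters agree on $W_K$. We conclude by the linear independence of irreducible characters.
\end{proof}

\subsection{Symmetry of the weights}

The next statement is a standard consequence of Hodge theory. We give the proof because $Y$ need not be projective.

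\begin{prop}\label{prop:symmetry}
For all $\ell$ and $m$, there is a Galois-equivariant perfect pairing
\[
H^m(Y_{\Kbar},\Q_\ell)\times H^m(Y_{\Kbar},\Q_\ell)\to\Q_\ell(-m).
\]
Consequently, the multiset of weights of $H^m_\lambda(Y)$ is invariant under $w\mapsto 2m-w$.
\end{prop}

\begin{proof}
We may assume that $Y$ is connected of dimension $n$. Chow's lemma and resolution of singularities give a birational morphism $\pi\colon Y'\to Y$ with $Y'$ smooth and projective over $K$. The map $\pi^\ast$ is injective on cohomology, since $\pi_\ast\pi^\ast$ is the identity.

Let $\eta$ be the class of an ample line bundle on $Y'$. By the hard Lefschetz theorem, every $x\in H^m(Y'_{\Kbar},\Q_\ell)$ is uniquely a sum $\sum_j\eta^jx_j$, where $j\geq\max(0,m-n)$ and $x_j\in H^{d_j}(Y'_{\Kbar},\Q_\ell)(-j)$ is primitive of degree $d_j=m-2j$. The formula
\[
Q(x,y)=\sum_j(-1)^{d_j(d_j-1)/2}\Tr(\eta^{n-d_j}x_jy_j)
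\]
defines a Galois-equivariant pairing with values in $\Q_\ell(-m)$.

Under Artin's comparison isomorphism, $Q$ comes from the pairing on $H^m(Y'(\C),\Q)$ given by the same formula. By the Hodge--Riemann relations, the latter is a polarization. A polarization is nondegenerate on every Hodge substructure, and in particular on $\pi^\ast H^m(Y(\C),\Q)$. This proves the first assertion. The second follows by applying $\WD$.
\end{proof}

\section{Independence of $\ell$}\label{sec:main}

\subsection{The main theorem}

Let $Y$ be a smooth proper variety over $K$. Put $b_w=0$ for every real number $w$ which is not a nonnegative integer.

\begin{thm}\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item[(a)] For some $\lambda$ and all $m$, every weight of $H^m_\lambda(Y)$ is at most $m$.
\item[(b)] $\dim\chi(Y)_m=(-1)^mb_m$ for all integers $m$, and $\dim\chi(Y)_w=0$ for $w\notin\Z$.
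\item[(c)] For all $\lambda$ and all $m$, every weight of $H^m_\lambda(Y)$ equals $m$.
\end{enumerate}
If they hold, then $Y$ is $\ell$-pure for every $\ell$, and:
\begin{enumerate}
\item the monodromy operator of $H^m_\ell(Y)$ is zero;
\item for $g\in W_K$, the trace of $g$ on $H^m_\ell(Y)$ is a rational number independent of $\ell$, and it is an integer if $g\in W_K^+$;
\item the kernel of the action of $I_K$ on $H^m_\ell(Y)$ is independent of $\ell$.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (c) implies (a). Under (a), Proposition~\ref{prop:symmetry} shows that all weights of $H^m_\lambda(Y)$ equal $m$ for the given $\lambda$. This gives (b).

Assume (b), and let $\lambda$ be any realization. Let $S_m$ be the multiset of weights of $H^m_\lambda(Y)$. Let $e_w$ and $o_w$ be the multiplicities of $w$ in the union of the $S_m$ over even and odd $m$, respectively. By Corollary~\ref{cor:chi} and (b),
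\[
e_w+o_w\geq\lvert e_w-o_w\rvert=b_w\quad\text{for all }w.
\]
On the other hand, $\sum_w(e_w+o_w)=\sum_m\#S_m=\sum_mb_m$. Hence $e_w+o_w=b_w$ for all $w$. In particular,
\begin{equation}\label{eq:second}
\sum_m\sum_{w\in S_m}w^2=\sum_mm^2b_m.
\end{equation}
Proposition~\ref{prop:symmetry} gives $\sum_{w\in S_m}w=mb_m$ for each $m$. Together with \eqref{eq:second}, this yields
\[
\sum_m\sum_{w\in S_m}(w-m)^2=\sum_mm^2b_m-2\sum_mm^2b_m+\sum_mm^2b_m=0.
\]
So every element of $S_m$ equals $m$, which proves (c).

Now assume (c). By \eqref{eq:N}, the operator $N$ lowers weights by $2$, which gives (i). Moreover,
\[
[H^m_\lambda(Y)]=(-1)^m\chi(Y)_m,
\]
so the character of $H^m_\lambda(Y)$ is independent of $\lambda$. We may replace $\iota$ by $\tau\circ\iota$ for any automorphism $\tau$ of $\C$, so the values of this character are rational. Therefore the characteristic polynomial of each $g\in W_K$ on $H^m_\ell(Y)$ has rational coefficients. For $g=\Phi$, all its complex roots have absolute value $q^{m/2}$. Thus $Y$ is $\ell$-pure.

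We check integrality. For $g\in I_K$, the eigenvalues are roots of unity. Let $g$ have degree $a>0$. By Lemma~\ref{lem:powers}, its eigenvalues on $H^m_\lambda(Y)$ have absolute value $q^{am/2}$, so no eigenvalue occurs in two degrees. Hence the inverse of every eigenvalue is a pole of the rational function
\[
\sum_{j\geq1}\sum_m(-1)^m\tr(g^j;H^m_\lambda(Y))\,T^j.
\]
By Theorem~\ref{thm:Ochiai}, this series has integer coefficients. So it has no pole in the open unit disk at any finite place of $\overline{\Q}$. The eigenvalues are thus algebraic integers, and (ii) follows.

Finally, $\sigma\in I_K$ acts with finite order, so it acts trivially exactly when its trace is $b_m$. Hence (ii) implies (iii).
\end{proof}

If $Y$ is $\ell$-pure for one prime, then (a) holds. So Theorem~\ref{intro:main} follows from Theorem~\ref{thm:main} and the properties of $\WD$ recalled in Section~\ref{sec:WD}.

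\begin{cor}
Let $Y$ be a smooth proper variety over a number field $F$. The finite set $S$ of finite places $v$ at which $Y_{F_v}$ is not $\ell$-pure does not depend on $\ell$. For each $m$ and $v\notin S$, the Frobenius-semisimplified Weil--Deligne representations of $H^m(Y_{\overline{F}},\Q_\ell)$ at $v$ are compatible for all $\ell$, including the residue characteristic of $v$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} at each $v$. The set $S$ is finite because it contains no place of good reduction \cite{WeilII}.
\end{proof}

\subsection{Threefolds}

\begin{thm}\label{thm:threefolds}
Let $Y$ be a smooth projective threefold over $K$. Suppose that all weights of $H^3_\lambda(Y)$ equal $3$ for one realization $\lambda$. Then, for every $m$, the class $[H^m_{\lambda'}(Y)]\in R$ is independent of the realization $\lambda'$.
\end{thm}

\begin{proof}
Put $\delta^m=[H^m_{\lambda'}(Y)]-[H^m_\lambda(Y)]$. It has dimension zero. In degrees $0$ and $1$, the cohomology of $Y$ is that of a smooth hyperplane section. For surfaces, the traces in each degree are rational and independent of $\ell$, including $\ell=p$ \cite[\S 10.2]{Shimizu}. So $\delta^0=\delta^1=0$. Hard Lefschetz gives $\delta^5=\delta^6=0$ and $\delta^4=\delta^2(-1)$. By Corollary~\ref{cor:chi},
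\begin{equation}\label{eq:three}
\delta^3=\delta^2+\delta^2(-1).
\end{equation}

In every realization, the weights on $H^2$ lie in $\{0,1,2,3,4\}$. This follows from de Jong's alterations \cite{deJong} and the weight spectral sequences \cite{RZ, Mokrane}, together with \cite{Tsuji} for $\ell=p$. Put $a=\dim\delta^2_0$ and $b=\dim\delta^2_1$. By Proposition~\ref{prop:symmetry}, $\delta^2_{4-w}$ is a Tate twist of the dual of $\delta^2_w$. Hence $\dim\delta^2_2=-2a-2b$.

For $w\neq3$, the hypothesis shows that $\delta^3_w$ is the class of an actual representation. By \eqref{eq:three},
\[
\delta^3_0=\delta^2_0,\qquad\delta^3_1=\delta^2_1,\qquad\delta^3_2=\delta^2_2+\delta^2_0(-1).
\]
Taking dimensions gives $a\geq0$, $b\geq0$, and $-a-2b\geq0$. So $a=b=0$, and these three representations are zero. Thus $\delta^2_w=0$ for $w\leq2$, and then $\delta^2=0$ by duality. It follows that $\delta^3=\delta^4=0$.
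\end{proof}

\section{Applications to integral models}\label{sec:models}

\begin{thm}\label{thm:singular}
Let $\calY$ be a proper $\calO_K$-scheme with smooth generic fiber $Y$, and let $\ell\neq p$. Suppose that the specialization maps $H^m(\calY_{\kbar},\Q_\ell)\to H^m(Y_{\Kbar},\Q_\ell)$ are all surjective. Then $Y$ is pure. For every $m$, the representation $H^m(Y_{\Kbar},\Q_{\ell'})$ is unramified for all $\ell'\neq p$, and $H^m(Y_{\Kbar},\Q_p)$ is crystalline. The characteristic polynomial of $\varphi^{[k:\F_p]}$ on $D_{\cris}(H^m(Y_{\Kbar},\Q_p))$ equals that of $\Phi$ on $H^m(Y_{\Kbar},\Q_\ell)$.
\end{thm}

\begin{proof}
The specialization map is Galois-equivariant. Its source is unramified and has weights at most $m$ by \cite[Corollaire 3.3.4]{WeilII}. So $I_K$ acts trivially on $H^m_\ell(Y)$, and condition (a) of Theorem~\ref{thm:main} holds. The assertions follow from (i)--(iii) of that theorem.
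\end{proof}

For a semistable model, condition (b) turns purity into a statement about point counts. Let $\calY$ be proper and strictly semistable over $\calO_K$, and let $D_1,\dots,D_s$ be the irreducible components of its special fiber. For a nonempty subset $J\subset\{1,\dots,s\}$, let $D_J^\circ$ be the locus of points which lie on $D_i$ exactly for $i\in J$. Put
\[
Z(T)=\exp\Bigl(\sum_{j\geq1}\frac{T^j}{j}\sum_{J\neq\emptyset}(1-q^j)^{\#J-1}\,\#D_J^\circ(\F_{q^j})\Bigr).
\]

\begin{cor}
The generic fiber $Y$ is pure if and only if $Z(T)=\prod_mP_m(T)^{(-1)^{m+1}}$ for polynomials $P_m\in1+T\C[T]$ of degree $b_m$ whose reciprocal roots have absolute value $q^{m/2}$. In that case $H^m(Y_{\Kbar},\Q_p)$ is crystalline, and $P_m(T)=\det(1-\Phi T;H^m_\ell(Y))$ for every prime $\ell$.
\end{cor}

\begin{proof}
Let $\ell\neq p$. The $i$-th sheaf of nearby cycles has stalk $\bigwedge^i(\Q_\ell(-1)^{\#J-1})$ along $D_J^\circ$, and $I_K$ acts unipotently on the cohomology of $Y_{\Kbar}$ \cite{RZ}. The trace formula therefore gives
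\[
Z(T)=\prod_m\det(1-\Phi T;H^m_\ell(Y))^{(-1)^{m+1}}.
\]
If $Y$ is pure, this is a factorization of the stated kind. Conversely, such a factorization gives condition (b) of Theorem~\ref{thm:main}. The factorization is unique because different $P_m$ have no common root. The remaining assertions follow from Theorem~\ref{thm:main}.
\end{proof}

\section{Applications to families: good reduction loci}\label{sec:loci}

\subsection{The locus where a lisse sheaf has weight zero}

Fix an odd prime $\ell\neq p$ and an embedding $\iota\colon\overline{\Q}_\ell\to\C$. All weights in this subsection are taken with respect to $\iota$.

We use the following consequence of Lafforgue's theorem. For a lisse $\overline{\Q}_\ell$-sheaf on a connected variety over a finite field, the multiset of weights is the same at all closed points. Indeed, two closed points can be joined by a chain of curves, so it suffices to treat an irreducible sheaf on a smooth curve. Such a sheaf is a constant twist of one whose determinant has finite order \cite[1.3.4]{WeilII}, and the latter is pure \cite[Th\'eor\`eme VII.6]{Lafforgue}.

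\begin{defn}
A lisse sheaf on a variety $X$ over $K$ has \emph{infinite local monodromy everywhere at infinity} if its pullback has infinite monodromy along every $K$-morphism $\Spec\Kbar((z))\to X$ which does not extend to $\Spec\Kbar[[z]]$.
\end{defn}

\begin{prop}\label{prop:locus}
Let $\bT$ be a torsion-free lisse $\Z_\ell$-sheaf on a variety $X$ over $K$. There is a unique retrocompact open subset $U\subset X^{\ad}$ whose classical points are those at which all weights of $\bT[\ell^{-1}]$ are zero. If $\bT$ has infinite local monodromy everywhere at infinity, then $U$ is quasi-compact.
\end{prop}

\begin{proof}
Every nonempty constructible subset of an affinoid of finite type over $K$ contains a classical point \cite[\S 4]{Huber}. So a retrocompact open subset is determined by its classical points, and $U$ is unique. Call a classical point \emph{good} if all weights there are zero.

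\emph{Step 1: a regular model.}
Take a finite \'etale cover of $X$ which trivializes $\bT/\ell$. Compactify each of its reduced irreducible components over $\calO_K$, and apply \cite[Theorem 6.5]{deJong}. We obtain a regular scheme $\calX$, proper and flat over $\calO_K$, a strict normal crossings divisor $D\subset\calX$ containing the special fiber $\calX_0$, and a proper surjection
\[
h\colon X':=\calX\smallsetminus D\to X
\]
such that $h^\ast\bT/\ell$ is constant. In particular, the monodromy of $h^\ast\bT$ is pro-$\ell$. Let $D_i$ be the irreducible components of $D$. By Lemma~\ref{lem:powers}, a classical point $x$ of $X'$ is good if and only if $h(x)$ is good.

\emph{Step 2: being good depends only on the specialization.}
Let $s\in\calX_0$ be a closed point whose residue field has $q_s$ elements. Put $J=\{i\mid s\in D_i\}$, and let $A$ be the henselization of $\calO_{\calX,s}$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, the restriction of $h^\ast\bT$ to $\Spec A\smallsetminus D$ is a representation $\rho$ of an extension
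\[
1\to\Z_\ell(1)^J\to\Pi_s\to\Gal(\kbar/k(s))\to1.
\]
Let $\phi\in\Pi_s$ lift geometric Frobenius. For $\gamma\in\Z_\ell(1)^J$ we have $\phi^{-1}\gamma\phi=\gamma^{q_s}$, so the eigenvalues of $\rho(\gamma)$ are roots of unity. They are congruent to $1$ modulo $\ell$, and $\ell$ is odd, so they equal $1$. Thus the abelian normal subgroup $\Z_\ell(1)^J$ acts unipotently, and it acts trivially on the semisimplification of $\rho[\ell^{-1}]$.

Call $s$ \emph{good} if all eigenvalues of $\rho(\phi)$ have absolute value $1$. Let $x$ be a classical point of $X'$ specializing to $s$. The map $\Spec\calO_{k(x)}\to\calX$ factors through $\Spec A$. A Frobenius lift of $k(x)$ therefore acts on the stalk at $x$ as $\rho(\gamma\phi^a)$, for some $\gamma\in\Z_\ell(1)^J$ and $a\geq1$. This operator has the same eigenvalues as $\rho(\phi)^a$. So $x$ is good if and only if $s$ is good.

\emph{Step 3: openness in the special fiber.}
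Suppose that $s$ is good, and let $\gamma\in\Z_\ell(1)^J$. Conjugation by $\rho(\phi)^{-1}$ multiplies $\log\rho(\gamma)$ by $q_s$. No two eigenvalues of $\rho(\phi)$ have ratio $q_s$, so $\log\rho(\gamma)=0$. Hence $h^\ast\bT$ is unramified at the generic point of $D_i$ for every $i\in J$. By purity of the branch locus, it extends to a lisse sheaf on
\[
\calX_J:=\calX\smallsetminus\bigcup_{i\notin J}D_i.
\]
The special fiber of $\calX_J$ is connected, because each of its irreducible components contains $s$. By the consequence of Lafforgue's theorem recalled above, all its closed points are good. So the good points of $\calX_0$ are the closed points of an open subset $\calV\subset\calX_0$.

Let $\spe\colon(\calX_K)^{\ad}\to\calX_0$ be the specialization map. The set $\spe^{-1}(\calV)$ is quasi-compact and open. Hence $U':=\spe^{-1}(\calV)\cap X'^{\ad}$ is a retrocompact open subset of $X'^{\ad}$. By Step 2, its classical points are exactly the good ones.

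\emph{Step 4: descent.}
The two inverse images of $U'$ in $(X'\times_XX')^{\ad}$ are retrocompact open subsets with the same classical points, so they are equal. Any two points of $X'^{\ad}$ with the same image in $X^{\ad}$ come from a point of this fiber product. Hence $U'=h^{-1}(U)$, where $U:=h(U')$.

The map $h\colon X'^{\ad}\to X^{\ad}$ is quasi-compact and closed. Its image contains all classical points, so it is surjective. The complement of $U$ is then the image of the complement of $U'$, so $U$ is open. If $W\subset X^{\ad}$ is quasi-compact and open, then $U\cap W=h(U'\cap h^{-1}(W))$ is quasi-compact. Thus $U$ has the required properties.

\emph{Step 5: quasi-compactness.}
Assume that $\bT$ has infinite local monodromy everywhere at infinity. Let $D_i$ be a component which is flat over $\calO_K$. Choose an arc $\Spec\Kbar[[z]]\to\calX_K$ which is transverse to $D_i$ and meets no other component of $D$. As $h$ is proper, the induced map $\Spec\Kbar((z))\to X$ does not extend over $\Spec\Kbar[[z]]$. So $h^\ast\bT$ is ramified along $D_i$, and Step 3 shows that $D_i$ does not meet $\calV$. Therefore $\spe^{-1}(\calV)\subset X'^{\ad}$. It follows that $U'$ and $U$ are quasi-compact.
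\end{proof}

\subsection{Good reduction loci and the conjecture of Liu and Zhu}

Let $f\colon Y\to X$ be a smooth proper morphism of varieties over $K$. Keep the odd prime $\ell\neq p$, and let $\bT^m$ be the quotient of $R^mf_\ast\Z_\ell$ by its torsion.

\begin{thm}\label{thm:locus}
There is a unique retrocompact open subset $U\subset X^{\ad}$ such that, for every classical point $x$ and every prime $\ell'$, the fiber $Y_x$ is $\ell'$-pure if and only if $x\in U$. If $\bigoplus_m\bT^m$ has infinite local monodromy everywhere at infinity, then $U$ is quasi-compact.
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:locus} to $\bT=\bigoplus_m(\bT^m\otimes\bT^m)(m)$. All weights of $\bT$ at $x$ are zero exactly when, for each $m$, all weights of $\bT^m$ at $x$ equal $m$. By Theorem~\ref{thm:main}, this is equivalent to $\ell'$-purity of $Y_x$, for any $\ell'$. For the last assertion, note that an automorphism acting trivially on $\bT^m\otimes\bT^m$ acts on $\bT^m$ by $\pm1$. So $\bT$ has infinite monodromy wherever $\bigoplus_m\bT^m$ does.
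\end{proof}

The following is an analogue of Raynaud's criterion for abelian varieties \cite[IX, 4.7]{SGA7}.

\begin{thm}\label{thm:cover}
Let $X'\to X$ be a finite \'etale cover which trivializes every $\bT^m/\ell$. At each classical point $x$ of $X'$ above $U$, and for every $m$, the sheaf $R^mf_\ast\Q_p$ is crystalline, and $R^mf_\ast\Q_{\ell'}$ is unramified for all $\ell'\neq p$.
\end{thm}

\begin{proof}
The fiber $Y_x$ is pure. By Theorem~\ref{thm:main}(i), the inertia group of $k(x)$ acts on the stalk of $\bT^m$ through a finite group. This group lies in the kernel of $\mathrm{GL}_{b_m}(\Z_\ell)\to\mathrm{GL}_{b_m}(\F_\ell)$, which is torsion-free because $\ell$ is odd. So inertia acts trivially on $H^m_\ell(Y_x)$. By Theorem~\ref{thm:main}(i) and (iii), for every prime $\ell'$ including $p$, inertia acts trivially on $H^m_{\ell'}(Y_x)$ and the monodromy operator is zero. This is the assertion.
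\end{proof}

\begin{rem}
Suppose that $f$ is projective of relative dimension three. Apply Proposition~\ref{prop:locus} to $(\bT^3\otimes\bT^3)(3)$. By Theorem~\ref{thm:threefolds}, the resulting open set $U_3\supset U$ is the locus where the cohomology of degree $3$ is pure, for all primes at once.
\end{rem}

\end{document}
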